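\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\BIS}{\#\textsc{BIS}}

\title{Polynomial-Time Sampling for \#BIS and Ferromagnets\\ via Zero-Freeness at a Single Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time sampler for the hard-core model on bounded-degree bipartite graphs, and for all bounded-degree log-supermodular Boolean spin systems with bounded interactions.
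The only further assumption is that the partition function has no complex zero within a constant distance of the given external fields.
We need no zero-free path to an easy instance, no hypothesis on pinned instances, and no description of the dominant phase. The Glauber dynamics may have exponential mixing time.
Consequently, a family of such instances can be hard to sample only if its zeros approach the given parameters, that is, only at a phase transition in the sense of Yang and Lee.

The proof has two parts.
On every instance, with or without zeros, a local subgradient recursion finds in polynomial time two configurations that enclose an exact sample and lie between exact samples at slightly shifted fields.
Then a potential-theoretic argument shows that zero-freeness at one point forces the disagreement clusters of a monotone coupling to have exponentially decaying volume. The dynamics therefore merges the two configurations in polynomial time.
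The sampler yields an FPRAS for ratios of partition functions within a phase.
Whether \#BIS has an FPRAS remains open.
\end{abstract}

\section{Introduction}

Counting independent sets and counting solutions of 2-CNF formulas have been test problems for counting algorithms since Valiant's work on \#P \cite{Val}.
Both are NP-hard to approximate \cite{DGGJ}.
Clinch, Gaspers, Mackenzie and Wang \cite{CGMW} asked how fast approximation can be, and obtained running times \(O^*(1.1869^n)\) and \(O^*(1.2373^n)\). Their algorithms separate the part of an instance that is tractable in polynomial time from a collection of hard cores.
The subsequent refutation of \#ETH gives exact algorithms with running time \(2^{O(n\log\log n/\sqrt{\log n})}\); see \cite{Gas}.
This settles the base of the exponent, but not which instances are tractable in polynomial time.

That question is least understood for bipartite graphs.
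Approximately counting their independent sets, the problem \BIS, is not known to have an FPRAS or to be NP-hard.
It is equivalent to \#\textsc{2-SAT} restricted to implications \cite{DGGJ} and to the ferromagnetic Ising model with arbitrary local fields \cite{GJ}, and it retains its full difficulty on bounded-degree graphs \cite{CGG}.
The fastest published algorithms for counting and sampling on all bipartite graphs, due to Liu and Yin \cite{LY}, take time \(\exp(\widetilde O(n^{1/3}))\).

A guiding idea in the area is that hardness comes from phase transitions.
Following Yang and Lee \cite{YL}, a phase transition is a real parameter value at which complex zeros of the partition function accumulate.
The algorithms that implement this idea, however, need much more than the absence of a transition at the point of interest.
Barvinok's interpolation method \cite{Bar,PR} needs a zero-free region that \emph{connects} the instance to a trivial one.
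The route from zeros to rapid mixing \cite{AASV,CLV} goes through control of \emph{all pinned} instances.
Low-temperature algorithms \cite{HPR,JKP} need an explicit list of ground states and a convergent expansion around them.

We show that bounded-degree ferromagnets can be sampled without any of this.
A zero-free neighbourhood of the instance itself is enough, however many transitions separate it from the known easy regimes.

\subsection{The Engine: Local Sandwich + Zero-Free Polydisc \texorpdfstring{$\Rightarrow$}{=>} Coalescence}

\paragraph{Setup.}
We identify \(x\in\{0,1\}^n\) with a subset of \([n]\).
For \(g:\{0,1\}^n\to\mathbb R\), put \(\partial_i g(x)=g(x\cup\{i\})-g(x\setminus\{i\})\).

\begin{definition}[Ferromagnet]
Let \(\Delta\ge2\) and \(B\ge1\).
A \emph{\((\Delta,B)\)-ferromagnet} is a function \(g\) with \(g(\emptyset)=0\), together with a graph on \([n]\) of maximum degree at most \(\Delta\), such that for every \(i\):
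\begin{enumerate}[(i)]
\item \(\partial_i g\) is nondecreasing, so that \(g\) is supermodular;
\item \(\partial_i g(x)\) depends only on the coordinates in the neighbourhood \(N(i)\);
\item \(|\partial_i g|\le B\).
\end{enumerate}
\end{definition}

For \(y\in\mathbb C^n\) and \(s\in\mathbb R\), define
\[
 Z(y)=\sum_x e^{g(x)+y\cdot x},\qquad
 \mu_s(x)=\frac{e^{g(x)+s|x|}}{Z(s\one)},\qquad \mu=\mu_0 .
\]
The task is to sample from \(\mu\). The external fields of the instance are part of \(g\), and may have different signs at different vertices.

\begin{definition}[Gap]
Let \(0<\delta\le1\). A ferromagnet has \emph{gap \(\delta\)} if \(Z(y)\neq0\) whenever \(|y_i|\le\delta\) for all \(i\).
\end{definition}

\paragraph{Two-stage sampler.}
\begin{enumerate}[(i)]
\item \emph{Enclose a sample.}
Compute \(Y^-\) and \(Y^+\) which, with high probability, satisfy
\[
 X^{-\delta/2}\le Y^-\le X^0\le Y^+\le X^{\delta/2}
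\]
in every coordinate. Here the \(X^s\sim\mu_s\) are exact samples that the algorithm does not know.
\item \emph{Close the enclosure.}
Run the Glauber dynamics from \(Y^-\) and \(Y^+\) with common randomness. If the two chains meet, they have also met the stationary chain between them.
\end{enumerate}

\subsection{Main Results}

\paragraph{1. Sampling from a gap at one point.}
\begin{theorem}\label{thm:main}
For all \(\Delta,B,\delta\) there are a constant \(C\) and a randomised algorithm with the following properties.
Given a \((\Delta,B)\)-ferromagnet and \(0<\varepsilon\le1/2\), it runs in time \(O((n/\varepsilon)^C)\) and outputs \(Y\in\{0,1\}^n\cup\{\bot\}\).
\begin{enumerate}[(a)]
\item On every instance, \(Y\) can be coupled with \(X\sim\mu\) so that \(\Pr[Y\notin\{X,\bot\}]\le\varepsilon\).
\item If the instance has gap \(\delta\), then in this coupling \(\Pr[Y\neq X]\le\varepsilon\).
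\end{enumerate}
\end{theorem}

By (a), the gap need not be verified before the algorithm is used.
By (b), frequent outputs of \(\bot\) are statistical evidence of a zero within distance \(\delta\).

\paragraph{2. An unconditional sandwich.}
Stage (i) works for every \((\Delta,B)\)-ferromagnet, in time \((n/\varepsilon)^{O(B^3\delta^{-3}\log\Delta)}\) (Theorem~\ref{thm:level} and Corollary~\ref{cor:sandwich}).

\paragraph{3. Zeros control the volume of disagreements.}
Under a gap, \(\mu(\cdot\mid x_i=0)\) and \(\mu(\cdot\mid x_i=1)\) have a monotone coupling whose disagreement set is connected and whose size has an exponential tail (Theorem~\ref{thm:tail}).
As a result, the dynamics forgets a constant change of field in polynomial time (Theorem~\ref{thm:quench}).

\paragraph{4. Applications.}
Theorem~\ref{thm:main} covers the hard-core model on arbitrary bounded-degree bipartite graphs at arbitrary fixed fugacities, and the ferromagnetic Ising model with mixed fields at any fixed temperature.
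It also gives an FPRAS for the ratio of two partition functions joined by a segment of gapped instances (Section~\ref{sec:apps}).
Table~\ref{tab:compare} compares the hypotheses.

\begin{table}[ht]
\centering
\caption{Algorithms that apply to bounded-degree bipartite hard-core models.}
\label{tab:compare}
\begin{tabular}{@{}lll@{}}
\toprule
Method & Hypothesis & Time\\
\midrule
Interpolation \cite{Bar,PR} & zero-free region reaching a trivial instance & polynomial\\
Spectral independence \cite{AASV,CLV} & control of all pinnings & polynomial\\
Polymers and contours \cite{HPR,JKP} & expansion around known ground states & polynomial\\
Variational method \cite{LY} & none & \(\exp(\widetilde O(n^{1/3}))\)\\
This work (sampling) & zero-free polydisc at the instance & polynomial\\
\bottomrule
\end{tabular}
\end{table}

We do not obtain an FPRAS for \BIS.
Even under a gap, we obtain samples and ratios but not the value of \(Z(0)\), because the usual reduction from counting to sampling passes through instances that may have no gap.
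The exponent \(C\) is large: our bound on it is exponential in \(\Delta\delta^{-1}\log(2/\delta)\).

\section{Overview and Roadmap}

\subsection{Finding the Phase}

A gap does not exclude metastability.
Consider the low-temperature Ising model on an expander with a small positive field. It has a gap by the Lee--Yang theorem \cite{YL}, yet the dynamics started from the negative phase remains there for exponential time.
In this example the sign of the field reveals the right phase.
With mixed fields, the right phase can vary from region to region and can be determined by entropy, so the algorithm has to find it.

We start from the variational principle of Liu and Yin \cite{LY}, which builds on an identity of Hazan and Jaakkola \cite{HJ}. It describes an exact sample as the best non-anticipating response to logistic noise.
We solve this problem for all uniform fields at once, using the classical correspondence between parametric submodular minimisation and a proximal problem \cite{Bach}.
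The unknown becomes the field \(w_i^*\) at which vertex \(i\) switches on.
We evaluate subgradient iterates recursively and only where they are needed, as is done in multistage stochastic programming \cite{ZJ}.

A bound on the objective value would control only the average vertex, and could leave small metastable islands.
We instead show that the iteration contracts the potential \(\sum_i\cosh(\theta(w_i-w_i^*))\).
After \(O(\log n)\) steps, \emph{every} \(w_i\) is accurate to within a small constant with high probability.
The recursion has bounded fan-out, so its total size is polynomial.

\subsection{Why One Point Suffices}

We grow a disagreement cluster \(D\) from a vertex, as in disagreement percolation \cite{BM}.
Keep this coupling fixed, and reweight its lower configuration by a field \(s\).
Let \(q(s)\) be the resulting weight of the event that the exploration lasts \(m\) steps.
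Monotonicity alone gives \(q(s)\lesssim e^{-sm/\Delta}\) for \(s>0\), and trivially \(q(s)\le1\) for \(s\le0\).
Neither bound says anything useful at \(s=0\).

The gap makes \(q\) holomorphic and of size \(e^{O(m)}\) on a disc, independently of \(n\).
The two real bounds on \(m^{-1}\log|q|\) meet in a concave corner at the origin, and a subharmonic function that is bounded above cannot reach such a corner.
Hence \(q(0)\) is exponentially small too.

Small clusters give a weak Poincar\'e inequality for the magnetisation, which allows the field to be changed slowly.
Weak Poincar\'e inequalities are used for sampling in \cite{EEGP,HMRW}, and mixing from a start in the right phase is studied in \cite{GS}.
Certifying the output by the meeting of two ordered chains is the idea of Propp and Wilson \cite{PW}.

\subsection{Structure of the Paper}

Section~\ref{sec:prelim} collects standard facts.
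Section~\ref{sec:sandwich} constructs the sandwich, and Section~\ref{sec:zeros} proves the tail bound. These two sections are independent.
Section~\ref{sec:sampler} combines them, and Section~\ref{sec:apps} treats the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Conventions}

Logarithms are natural, and vectors are compared coordinatewise.
For a scalar \(s\) we abbreviate \(Z(s\one)\) to \(Z(s)\).
For \(R\subseteq[n]\) and \(\sigma\in\{0,1\}^R\), we write \(Z_\sigma(s)\) for the part of this sum with \(x_R=\sigma\).
For \(v\in\mathbb R^n\), the vector \(\one[v<s]\) indicates the set \(\{i:v_i<s\}\).

A ferromagnet is given by its graph and the tables of the functions \(\partial_i g\).
As in the basic model of \cite{LY}, real arithmetic, \(\exp\), \(\log\) and uniform draws from \((0,1)\) have unit cost.
A \emph{logistic} variable \(\xi\) has \(\Pr[\xi\le t]=1/(1+e^{-t})\). Integrating its tail gives
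\begin{equation}\label{eq:logistic}
 \E\max(a,b+\xi)=\log(e^a+e^b).
\end{equation}

\subsection{Monotone Spin Systems}

We use three properties of a \((\Delta,B)\)-ferromagnet.
\begin{enumerate}[(F1)]
\item For \(j\notin R\), the probability \(\mu_s(x_j=1\mid x_R=\sigma)\) is nondecreasing in \(\sigma\) and in \(s\), by Holley's inequality \cite{Hol}.
Its log-odds lie in \([s-B,s+B]\).
In particular, \(\mu_s\) is stochastically increasing in \(s\).
\item If \(\sigma,\sigma'\in\{0,1\}^R\) agree at every vertex with a neighbour outside \(R\), then they induce the same conditional law outside \(R\).
Indeed, that law is determined by the functions \(\partial_jg\) with \(j\notin R\).
\item A step of the \emph{Glauber dynamics} \(P_s\) draws \(i\in[n]\) and \(u\in(0,1)\) uniformly. It sets \(x_i=1\) if \(u\le 1/(1+e^{-s-\partial_ig(x)})\), and \(x_i=0\) otherwise.
For fixed \((i,u)\), the new state is nondecreasing in \(x\) and \(s\).
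The operator \(P_s\) is an average of orthogonal projections in \(L^2(\mu_s)\), so it is self-adjoint with spectrum in \([0,1]\).
\end{enumerate}

\section{The Local Sandwich}\label{sec:sandwich}

Throughout this section, \(g\) is an arbitrary \((\Delta,B)\)-ferromagnet. No gap is assumed.

\subsection{Switching Fields}

Let \(\xi_1,\dots,\xi_n\) be independent logistic variables.
A random vector is \emph{causal} if its \(i\)-th coordinate is a function of \(\xi_1,\dots,\xi_i\) for each \(i\).
For \(s\in\mathbb R\), define a causal vector \(X^s\) one coordinate at a time. If its first \(i-1\) coordinates form the word \(\sigma\), set
\[
 X_i^s=1\iff \log Z_{\sigma1}(s)+\xi_i>\log Z_{\sigma0}(s).
\]
Then \(X^s\sim\mu_s\). By (F1) and induction on \(i\), the vector \(X^s\) is nondecreasing in \(s\).
The \emph{switching field} of \(i\) is
\[
 w_i^*=\inf\{s:X_i^s=1\}.
\]
The vector \(w^*\) is causal, and (F1) gives \(|w_i^*+\xi_i|\le B\).
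For every \(\xi\), we have \(X^s=\one[w^*<s]\) for all but finitely many \(s\).

Put \(f_s(x)=g(x)+\sum_i(\xi_i+s)x_i\). The next lemma is the variational principle of \cite{HJ,LY}.

\begin{lemma}\label{lem:causal}
Every causal \(x\in\{0,1\}^n\) satisfies \(\E f_s(x)\le\E f_s(X^s)\).
\end{lemma}
\begin{proof}
Let \(V_i=\log Z_{x_1\cdots x_i}(s)\), so that \(V_0=\log Z(s)\) and \(V_n=g(x)+s|x|\).
By \eqref{eq:logistic},
\[
 \E[V_i+\xi_ix_i\mid\xi_1,\dots,\xi_{i-1}]\le V_{i-1},
\]
with equality for \(x=X^s\). Taking expectations and summing gives \(\E f_s(x)\le\log Z(s)=\E f_s(X^s)\).
\end{proof}

\subsection{The Greedy Vector and the Drift Inequality}

For \(w\in\mathbb R^n\), order the vertices by the pairs \((w_j,j)\), compared lexicographically. Define
\[
 p_i(w)=\partial_ig\bigl(\{j:(w_j,j)<(w_i,i)\}\bigr).
\]
The value \(p_i(w)\) depends only on \(w_i\) and the \(w_j\) with \(j\in N(i)\).
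By telescoping,
\begin{equation}\label{eq:telescope}
 g(\one[w<s])=\sum_{i:\,w_i<s}p_i(w),\qquad\text{and in particular}\qquad \sum_ip_i(w)=g([n]).
\end{equation}

\begin{lemma}\label{lem:greedy}
Let \(v,w\in\mathbb R^n\).
\begin{enumerate}[(a)]
\item If \(d_i=\psi(w_i-v_i)\) for a nondecreasing function \(\psi\), then \(\langle p(w)-p(v),d\rangle\ge0\).
\item \(\langle v,p(v)\rangle\ge\langle v,p(w)\rangle\).
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) we use the argument of Crandall and Tartar \cite{CT}.
The vector \(d\) is a constant vector plus a nonnegative combination of indicators of sets \(A=\{i:w_i-v_i>a\}\).
Constant vectors contribute zero by \eqref{eq:telescope}. It therefore suffices to show that \(\sum_{i\in A}p_i(w)\ge\sum_{i\in A}p_i(v)\).
Adding a constant to all coordinates of \(v\) does not change \(p(v)\), so we may take \(a=0\).

Let \(u=\max(v,w)\), which equals \(w\) on \(A\) and \(v\) elsewhere.
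For \(i\in A\), every predecessor of \(i\) under \(u\) is a predecessor under \(w\). Supermodularity gives \(p_i(u)\le p_i(w)\).
Likewise \(p_i(u)\le p_i(v)\) for \(i\notin A\). Hence
\[
 \sum_{i\in A}p_i(w)+\sum_{i\notin A}p_i(v)\ge\sum_ip_i(u)=\sum_ip_i(v),
\]
which proves (a).

For (b), note that \(p(tw)=p(w)\) for \(t>0\). Thus (a) gives \(\langle p(w)-p(v),tw-v\rangle\ge0\). Let \(t\to0\).
\end{proof}

\begin{lemma}[Drift]\label{lem:drift}
Let \(w\) be causal with \(|w_i+\xi_i|\le B\) for all \(i\). Put \(\zeta=w-w^*\). For every \(\theta>0\),
\[
 \E\sum_i\bigl(w_i+\xi_i+p_i(w)\bigr)\sinh(\theta\zeta_i)\ \ge\ \E\sum_i\zeta_i\sinh(\theta\zeta_i).
\]
\end{lemma}
\begin{proof}
Let \(J(v)=\frac12\sum_i(v_i+\xi_i)^2+\langle v,p(v)\rangle\).
For \(M>\max_i|v_i|\), equation \eqref{eq:telescope} gives
\[
 \int_{-M}^Mf_s(\one[v<s])\,ds=\sum_i\int_{v_i}^M\bigl(\xi_i+s+p_i(v)\bigr)\,ds
 =\tfrac12\sum_i(\xi_i+M)^2+Mg([n])-J(v).
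\]
Consequently
\[
 J(v)-J(w^*)=\int_{\mathbb R}\bigl(f_s(X^s)-f_s(\one[v<s])\bigr)\,ds .
\]
Suppose that \(v\) is causal and \(\max_i|v_i-w_i^*|\le b\) for a constant \(b\).
The integrand is then bounded in absolute value by \((2B+b)\sum_i\one[|s-w_i^*|\le b]\).
Fubini's theorem and Lemma~\ref{lem:causal} give \(\E[J(v)-J(w^*)]\ge0\).

Now put \(d_i=\sinh(\theta\zeta_i)\), which is bounded because \(|\zeta_i|\le2B\). Take \(v=w^*+td\) with \(t>0\).
Convexity of the square and Lemma~\ref{lem:greedy}(b) give
\[
 J(v)-J(w^*)\le t\,\langle v+\xi+p(v),d\rangle .
\]
For \(t<1/(\theta\cosh(2B\theta))\), the map \(z\mapsto z-t\sinh(\theta z)\) is strictly increasing on \([-2B,2B]\).
So \(d_i\) is a nondecreasing function of \(w_i-v_i=\zeta_i-td_i\), and Lemma~\ref{lem:greedy}(a) gives \(\langle p(v),d\rangle\le\langle p(w),d\rangle\).
It follows that
\[
 \E\langle w^*+td+\xi+p(w),d\rangle\ge0 .
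\]
Let \(t\to0\) and substitute \(w^*=w-\zeta\).
\end{proof}

\subsection{The Recursion}

Given \(0<\rho\le1\) and \(0<\varepsilon\le1/2\), set
\[
 \theta=\frac2\rho\log\frac{6n}\varepsilon,\qquad
 \eta=\frac{\rho}{16B^2\theta},\qquad
 \gamma=\frac{\rho^2}{64B^2},\qquad
 K=\left\lceil\frac{2B\theta}{\gamma}\right\rceil .
\]
Each call of Algorithm~\ref{alg:level} uses its own independent randomness. Nothing is memoised.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{\textsc{Level}\((i,k;\xi_1,\dots,\xi_i)\)}\label{alg:level}
\lIf{\(k=0\)}{\Return \(-\xi_i\)}
set \(\xi'_j\gets\xi_j\) for \(j\le i\), and draw fresh logistic variables \(\xi'_j\) for \(j>i\)\;
\lFor{\(j\in N(i)\cup\{i\}\)}{\(a_j\gets\textsc{Level}(j,k-1;\xi'_1,\dots,\xi'_j)\)}
\Return \(a_i-\eta\bigl(a_i+\xi_i+p_i(a)\bigr)\)\;
\end{algorithm}

Let \(w^{(k)}\) be the vector obtained by calling \(\textsc{Level}(i,k;\xi_1,\dots,\xi_i)\) once for each \(i\), with a common \(\xi\).

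\begin{theorem}\label{thm:level}
With probability at least \(1-\varepsilon\), we have \(|w_i^{(K)}-w_i^*|<\rho\) for all \(i\).
The vector \(w^{(K)}\) is computed in time \((n/\varepsilon)^{O(B^3\rho^{-3}\log\Delta)}\).
\end{theorem}
\begin{proof}
\emph{Correctness.}
The returned value plus \(\xi_i\) equals \((1-\eta)(a_i+\xi_i)-\eta p_i(a)\), and \(\eta\le1\).
By induction, \(|w_i^{(k)}+\xi_i|\le B\) always holds. Define
\[
 \Phi_k=\E\sum_i\cosh\bigl(\theta(w_i^{(k)}-w_i^*)\bigr).
\]

Fix \(k\), and write \(w=w^{(k)}\), \(\zeta=w-w^*\) and \(G=w+\xi+p(w)\). Then \(|G_i|\le2B\).
Consider the call that produces \(w_i^{(k+1)}\).
Inside it, \((\xi',(a_j)_{j\in N(i)\cup\{i\}})\) has the same law as \((\xi,(w_j)_{j\in N(i)\cup\{i\}})\).
By causality, \(w_i^*\) takes the same value at \(\xi'\) as at \(\xi\).
Hence \(w_i^{(k+1)}-w_i^*\) has the same law as \(\zeta_i-\eta G_i\).

For \(|b|\le1\), the inequality \(e^b\le1+b+b^2\) gives \(\cosh(a-b)\le(1+b^2)\cosh a-b\sinh a\).
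Apply this with \(a=\theta\zeta_i\) and \(b=\eta\theta G_i\), for which \(b^2\le\gamma\).
Once the internal randomness of all calls is fixed, \(w\) is causal. Lemma~\ref{lem:drift} therefore applies and yields
\[
 \Phi_{k+1}\le(1+\gamma)\Phi_k-\eta\theta\,\E\sum_i\zeta_i\sinh(\theta\zeta_i).
\]
For every real \(z\),
\[
 z\sinh(\theta z)\ge\frac\rho2\bigl(\cosh(\theta z)-e^{\theta\rho/2}\bigr).
\]
Indeed, the right side is nonpositive when \(|z|\le\rho/2\), and otherwise we use \(\sinh(\theta|z|)\ge\cosh(\theta z)-1\).
Since \(\eta\theta\rho/2=2\gamma\), we obtain
\[
 \Phi_{k+1}\le(1-\gamma)\Phi_k+2\gamma ne^{\theta\rho/2}.
\]
As \(\Phi_0\le ne^{2B\theta}\), this gives \(\Phi_K\le n+2ne^{\theta\rho/2}\le3ne^{\theta\rho/2}\).
By Markov's inequality, some coordinate has error at least \(\rho\) with probability at most
\(2e^{-\theta\rho}\Phi_K\le6ne^{-\theta\rho/2}=\varepsilon\).

\emph{Running time.}
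A call makes at most \(\Delta+1\) recursive calls and does \(O(n)\) other work.
The total is \(O(n^2(\Delta+1)^K)\), and \(K=\lceil256B^3\rho^{-3}\log(6n/\varepsilon)\rceil\).
\end{proof}

\begin{corollary}[Sandwich]\label{cor:sandwich}
Put \(Y^-=\one[w^{(K)}<-\rho]\) and \(Y^+=\one[w^{(K)}<\rho]\). With probability at least \(1-\varepsilon\),
\[
 X^{-2\rho}\le Y^-\le X^0\le Y^+\le X^{2\rho}.
\]
\end{corollary}
\begin{proof}
Assume the event of Theorem~\ref{thm:level}.
If \(X_i^s=1\), then \(w_i^*\le s\), so \(w_i^{(K)}<s+\rho\).
If \(w_i^{(K)}<s+\rho\), then \(w_i^*<s+2\rho\), so \(X_i^{s+2\rho}=1\).
Take \(s=-2\rho\) and \(s=0\).
\end{proof}

\section{From Zero-Freeness to Small Disagreement Clusters}\label{sec:zeros}

In this section \(g\) is a \((\Delta,B)\)-ferromagnet with gap \(\delta\).

\subsection{Complex Probabilities of Local Events}

\begin{lemma}\label{lem:local}
For complex \(|s|\le\delta/2\), every \(R\subseteq[n]\) and every \(\sigma\in\{0,1\}^R\),
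\[
 |Z_\sigma(s)/Z(s)|\le(5/\delta)^{|R|}.
\]
\end{lemma}
\begin{proof}
Consider the multi-affine polynomial
\[
 Q(u)=\sum_{\sigma\in\{0,1\}^R}\frac{Z_\sigma(s)}{Z(s)}\prod_{j\in R}(1+u_j)^{\sigma_j}
 =\sum_{A\subseteq R}c_A\prod_{j\in A}u_j,\qquad c_\emptyset=1 .
\]
It equals \(Z(y)/Z(s)\), where \(y_j=s+\log(1+u_j)\) on \(R\) and \(y_j=s\) elsewhere.
If all \(|u_j|\le\delta/4\), then \(|\log(1+u_j)|\le\delta/2\), so \(Q(u)\ne0\).

Set \(u_j=t\) on \(A\) and \(u_j=0\) elsewhere.
The resulting polynomial in \(t\) has constant term \(1\) and no root with \(|t|\le\delta/4\).
If \(c_A\neq0\), then \(c_A\) is its leading coefficient and its degree is \(|A|\). Thus \(|c_A|\le(4/\delta)^{|A|}\).
Finally, substitute \(u_j=z_j-1\) and compare coefficients:
\[
 |Z_\sigma(s)/Z(s)|\le\sum_A|c_A|\le(1+4/\delta)^{|R|}\le(5/\delta)^{|R|}.\qedhere
\]
\end{proof}

\subsection{A Corner Lemma}

\begin{lemma}\label{lem:corner}
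Let \(L,\beta,m>0\), and let \(F\) be holomorphic in a neighbourhood of the closed unit disc. Suppose that
\[
 |F(z)|\le e^{Lm}\quad(|z|\le1),\qquad |F(t)|\le e^{-\beta m\max(t,0)}\quad(-1\le t\le1).
\]
Then \(|F(0)|\le e^{-cm}\), where \(c=2\beta\pi^{-2}e^{-6(1+L/\beta)}\).
\end{lemma}
\begin{proof}
We may assume \(F(0)\ne0\). The function \(u=m^{-1}\log|F|\) is subharmonic.
For \(z=re^{\mathrm i\alpha}\) in the upper half-disc, define
\begin{align*}
 h_1(z)&=\frac1\pi\operatorname{Im}\bigl(z(\mathrm i\pi-\log z)\bigr)
 =\frac r\pi\Bigl((\pi-\alpha)\cos\alpha+\sin\alpha\,\log\frac1r\Bigr),\\
 h_2(z)&=\frac2\pi\arg\frac{1+z}{1-z}=\frac2\pi\arctan\frac{2r\sin\alpha}{1-r^2}.
\end{align*}
Both functions are bounded and harmonic.
On the open diameter, \(h_1(t)=\max(t,0)\) and \(h_2=0\).
On the open semicircle, \(h_1\le1\) and \(h_2=1\).
Hence \(u\le-\beta h_1+(L+\beta)h_2\) on the boundary, except possibly at \(\pm1\).
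By the extended maximum principle \cite{Ran}, which allows finitely many exceptional boundary points for a function bounded above, the inequality holds throughout the half-disc.
The same argument applies to \(u(\bar z)\).

Now average over a circle of radius \(r\le1/2\).
The mean of \(h_1\) over \(\alpha\in[0,\pi]\) is \(2r\pi^{-2}(1+\log(1/r))\).
Since \(h_2\le\frac{16}{3\pi}r\sin\alpha\), the mean of \(h_2\) is at most \(\frac{32}{3}r\pi^{-2}\).
The sub-mean-value inequality gives
\[
 u(0)\le\frac{2r}{\pi^2}\Bigl(\frac{16}3(L+\beta)-\beta-\beta\log\frac1r\Bigr).
\]
With \(r=e^{-6(1+L/\beta)}\), the right side is at most \(-2\beta r/\pi^2\).
\end{proof}

\subsection{The Exploration Coupling}

Fix a vertex \(i\). We construct \(X\) and \(X'\) on a growing revealed set \(R\), starting from \(R=\{i\}\), \(X_i=0\) and \(X_i'=1\).
While some unrevealed vertex is adjacent to a revealed vertex where \(X\) and \(X'\) differ, take the least such vertex \(j\). Draw a fresh uniform \(U\in(0,1)\), set
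\[
 X_j=\one\bigl[U\le\mu(x_j=1\mid x_R=X_R)\bigr],\qquad
 X'_j=\one\bigl[U\le\mu(x_j=1\mid x_R=X'_R)\bigr],
\]
and add \(j\) to \(R\).
When no such vertex remains, the two conditional laws outside \(R\) agree by (F2). We complete \(X\) and \(X'\) with a common sample from that law.

By (F1), \(X\le X'\). The set \(D=X'\setminus X\) is connected and contains \(i\).
Given the transcript up to any step, \(X\) has law \(\mu(\cdot\mid x_R=X_R)\) and \(X'\) has law \(\mu(\cdot\mid x_R=X'_R)\). This follows by induction on the number of unrevealed vertices.
In particular, \(X\sim\mu(\cdot\mid x_i=0)\) and \(X'\sim\mu(\cdot\mid x_i=1)\).

\begin{theorem}\label{thm:tail}
Let \(A_0=5e^B/\delta\). There is \(c=c(\Delta,\delta)>0\) such that, for every vertex \(i\) and every integer \(m\ge1\),
\[
 \Pr[|D|>m]\le A_0e^{-cm}.
\]
\end{theorem}
\begin{proof}
Let \(\mathcal A\) be the event that the exploration reveals at least \(m\) vertices besides \(i\).
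If \(|D|>m\), then \(\mathcal A\) occurs.
On \(\mathcal A\) we have \(|D|\ge m/\Delta\), since each of these vertices has a neighbour in \(D\).
For complex \(s\), define
\[
 q(s)=\mu(x_i=0)\,\frac{Z(0)}{Z(s)}\;\E\bigl[\one_{\mathcal A}\,e^{s|X|}\bigr].
\]
The coupling does not depend on \(s\), so \(q\) is holomorphic near the disc \(|s|\le\delta/2\).
Write \(a=\mu(x_i=0)\). By (F1), both \(1/a\) and \(1/(1-a)\) are at most \(1+e^B\le A_0\).

\emph{Real fields.}
For real \(s\), dropping the indicator gives \(0\le q(s)\le\mu_s(x_i=0)\le1\).
For \(s\ge0\), use \(|X|=|X'|-|D|\) to obtain
\[
 q(s)\le e^{-sm/\Delta}\,a\,\frac{Z(0)}{Z(s)}\,\E e^{s|X'|}
 =e^{-sm/\Delta}\,\frac{a}{1-a}\,\mu_s(x_i=1).
\]
Together these give \(q(s)/a\le A_0e^{-\max(s,0)m/\Delta}\) for all real \(s\).

\emph{Complex fields.}
Split \(\mathcal A\) according to the transcript \(\tau\) of the first \(m\) steps.
There are at most \(3^m\) transcripts. Each determines a set \(R\ni i\) of size \(m+1\) and an assignment \(\sigma=X_R\).
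Since \(\E[e^{s|X|}\mid\tau]=Z_\sigma(s)/Z_\sigma(0)\),
\[
 q(s)=\sum_\tau\frac{a\Pr[\tau]}{\mu(x_R=\sigma)}\cdot\frac{Z_\sigma(s)}{Z(s)} .
\]
The first factor is at most \(1\), because \(\Pr[\tau]\le\Pr[X_R=\sigma]=\mu(x_R=\sigma)/a\).
By Lemma~\ref{lem:local}, for \(|s|\le\delta/2\),
\[
 |q(s)|/a\le2e^B\,3^m(5/\delta)^{m+1}\le A_0(30/\delta)^m .
\]

Apply Lemma~\ref{lem:corner} to \(F(z)=q(\delta z/2)/(aA_0)\), with \(L=\log(30/\delta)\) and \(\beta=\delta/(2\Delta)\).
It gives \(\Pr[\mathcal A]=q(0)/a\le A_0e^{-cm}\).
\end{proof}

\section{The Sampler}\label{sec:sampler}

\subsection{A Weak Poincar\'e Inequality for Spins}

For \(h:\{0,1\}^n\to\mathbb R\), put \(\mathcal D(h)=\sum_j\E_\mu[(\partial_jh)^2]\).

\begin{lemma}\label{lem:wpi}
Let \(g\) be a \((\Delta,B)\)-ferromagnet with gap \(\delta\), and let \(A_0,c\) be as in Theorem~\ref{thm:tail}.
For all \(i\), all \(h\) and all integers \(m\ge1\),
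\[
 |\Cov_\mu(x_i,h)|\le(2\Delta^2e^B)^m\sqrt{\mathcal D(h)}+A_0e^{-cm}\|h\|_\infty .
\]
\end{lemma}
\begin{proof}
With \(a=\mu(x_i=0)\), the covariance equals \(a(1-a)\E[h(X')-h(X)]\).
By Theorem~\ref{thm:tail}, the event \(|D|>m\) contributes at most the second term.

A connected set of size \(k\) containing \(i\) is the vertex set of a walk of length \(2(k-1)\) from \(i\).
So there are at most \(\Delta^{2m}\) such sets with \(k\le m\).
Fix one, \(A=\{j_1,\dots,j_k\}\).
For \(x\) disjoint from \(A\), we have \(a\Pr[X=x,\,D=A]\le\mu(x)\) and
\[
 h(x\cup A)-h(x)=\sum_{l=1}^k\partial_{j_l}h(z_l),\qquad z_l=x\cup\{j_1,\dots,j_{l-1}\}.
\]
For each \(l\), the map \(x\mapsto z_l\) is injective and \(\mu(x)\le e^{Bm}\mu(z_l)\).
The event \(D=A\) therefore contributes at most
\[
 e^{Bm}\sum_{l}\E_\mu|\partial_{j_l}h|\le(2e^B)^m\sqrt{\mathcal D(h)} .
\]
Summing over \(A\) completes the proof.
\end{proof}

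\subsection{Relaxation After a Change of Field}

\begin{lemma}\label{lem:step}
There is \(C_1=C_1(\Delta,B,\delta)\) with the following property.
Let \(g\) be a \((\Delta,B)\)-ferromagnet with gap \(\delta\), let \(|t|\le1/n\) and \(0<\varepsilon\le1/2\), and let \(T\ge(n/\varepsilon)^{C_1}\).
Then \(\mu_tP_0^T\) is within total variation distance \(\varepsilon\) of \(\mu\).
\end{lemma}
\begin{proof}
The density \(f=\mu_t/\mu\) is at most \(e\).
By reversibility, \(\mu_tP_0^T\) has density \(h=P_0^Tf\), and \(\|h\|_\infty\le e\).
The conditional variance of a spin given all the others is at least \(e^{-B}/4\).
Also \((1-\lambda)\lambda^{2T}\le1/(2T)\) on \([0,1]\). Hence (F3) gives
\[
 \mathcal D(h)\le4e^Bn\,\langle h,(I-P_0)h\rangle_\mu\le\frac{2e^{B+2}n}{T}.
\]

The laws \(\mu_t\) and \(\mu\) are stochastically ordered, and therefore so are \(\mu_tP_0^T\) and \(\mu\).
Two distinct ordered configurations differ in size by at least one.
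The total variation distance is thus at most the difference of the expected sizes, which by Lemma~\ref{lem:wpi} is
\[
 \Bigl|\sum_i\Cov_\mu(x_i,h)\Bigr|\le n(2\Delta^2e^B)^m\sqrt{2e^{B+2}n/T}+enA_0e^{-cm}.
\]
Take \(m=\lceil c^{-1}\log(2enA_0/\varepsilon)\rceil\), so that the second term is at most \(\varepsilon/2\).
Then \((2\Delta^2e^B)^m\) is polynomial in \(n/\varepsilon\), so the first term is at most \(\varepsilon/2\) when \(C_1\) is large enough.
\end{proof}

\begin{theorem}\label{thm:quench}
There is \(C_2=C_2(\Delta,B,\delta)\) with the following property.
Let \(g\) be a \((\Delta,B)\)-ferromagnet with gap \(\delta\), and let \(0<\varepsilon\le1/2\).
Let \(S\le S'\) have laws \(\mu\) and \(\mu_{\delta/2}\), and run \(P_0\) from both with common updates, drawn independently of \((S,S')\).
After any \(T\ge(n/\varepsilon)^{C_2}\) steps, the chains agree with probability at least \(1-\varepsilon\).
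The same holds for \(S'\le S\) with \(S'\sim\mu_{-\delta/2}\).
\end{theorem}
\begin{proof}
Put \(s_k=(1-k/n)\delta/2\) for \(0\le k\le n\).
Each function \(g(x)+s_k|x|\) is a \((\Delta,B+1)\)-ferromagnet with gap \(\delta/2\).
Let \(T_1\) be the number of steps that Lemma~\ref{lem:step} requires for these parameters and error \(\varepsilon/n^2\).

Introduce a third chain, started at \(S'\) and driven by the same updates. In stage \(k=1,\dots,n\) it makes \(T_1\) steps of \(P_{s_k}\).
Since \(s_{k-1}-s_k\le1/n\), stage \(k\) maps \(\mu_{s_{k-1}}\) to within \(\varepsilon/n^2\) of \(\mu_{s_k}\).
Markov kernels do not increase total variation distance, so the final law of the third chain is within \(\varepsilon/n\) of \(\mu\).
Its expected size therefore exceeds that of the stationary chain by at most \(\varepsilon\).

All \(s_k\) are nonnegative. By (F3), the \(P_0\)-chain from \(S'\) always lies above the stationary chain and below the third chain.
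So all three agree at time \(nT_1\) with probability at least \(1-\varepsilon\).
Once the two \(P_0\)-chains agree, they agree forever.
The negative case is symmetric.
\end{proof}

\subsection{The Full Algorithm}

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{\textsc{Sample}\((g,\delta,\varepsilon)\)}
draw independent logistic variables \(\xi_1,\dots,\xi_n\)\;
compute \(Y^-,Y^+\) as in Corollary~\ref{cor:sandwich}, with \(\rho=\delta/4\) and error \(\varepsilon/3\)\;
apply the same \(\lceil(3n/\varepsilon)^{C_2}\rceil\) fresh random updates of \(P_0\) to \(Y^-\) and to \(Y^+\)\;
\leIf{\(Y^-=Y^+\)}{\Return \(Y^+\)}{\Return \(\bot\)}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The running time follows from Theorem~\ref{thm:level}.
With probability at least \(1-\varepsilon/3\), after line 2 we have
\[
 X^{-\delta/2}\le Y^-\le X^0\le Y^+\le X^{\delta/2}.
\]
In the analysis, apply the updates of line 3 to all five configurations. By (F3), they preserve this ordering.
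Let \(X\) be the final state of the chain started at \(X^0\).
The updates are independent of \(\xi\) and their number is fixed, so \(X\sim\mu\).

If the ordering holds and the output is not \(\bot\), then the output is \(X\). This proves (a).
If the instance has gap \(\delta\), then by Theorem~\ref{thm:quench} each of the two outer chains ends at \(X\) with probability at least \(1-\varepsilon/3\).
When both do and the ordering holds, all five chains end at \(X\). A union bound proves (b).
\end{proof}

\section{Applications}\label{sec:apps}

In this section an output of \(\bot\) is replaced by the empty set.

\subsection{Independent Sets in Bipartite Graphs}

Let \(G\) be a bipartite graph with sides \(U\) and \(W\), and with positive fugacities \(\lambda_v\).
The hard-core model gives an independent set \(I\) probability \(\prod_{v\in I}\lambda_v/Z_G(\lambda)\), where \(Z_G\) is the multivariate independence polynomial.
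When all fugacities equal \(1\), this is the uniform distribution.

\begin{corollary}
Fix \(d\ge2\), \(\kappa\ge1\) and \(0<\delta\le1\).
Let \(G\) have \(n\) vertices and maximum degree at most \(d\), with fugacities in \([1/\kappa,\kappa]\).
Suppose that \(Z_G\) does not vanish when each \(\lambda_v\) with \(v\in U\) is replaced by \(\lambda_ve^{y_v}\), for any complex \(|y_v|\le\delta\).
Then the hard-core model on \(G\) can be sampled within total variation distance \(\varepsilon\) in time polynomial in \(n/\varepsilon\).
\end{corollary}
\begin{proof}
Sum out \(W\). Up to a constant factor, \(S\subseteq U\) has weight \(e^{g(S)}\), where
\[
 g(S)=\sum_{v\in S}\log\lambda_v-\sum_{u\in N_G(S)}\log(1+\lambda_u).
\]
The increment
\[
 \partial_vg(S)=\log\lambda_v-\sum_{u\in N_G(v)\setminus N_G(S\setminus\{v\})}\log(1+\lambda_u)
\]
is nondecreasing in \(S\) and depends only on the vertices at distance two from \(v\).
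So \(g\) is a \((d^2,\,\log\kappa+d\log(1+\kappa))\)-ferromagnet, and the hypothesis says that it has gap \(\delta\).
Sample \(S\) by Theorem~\ref{thm:main}. Then add each \(u\in W\setminus N_G(S)\) independently with probability \(\lambda_u/(1+\lambda_u)\).
\end{proof}

\subsection{The Ising Model with Mixed Fields}

Consider spins \(\sigma\in\{-1,1\}^n\) with weight \(\exp(\sum_{ij\in E}J_{ij}\sigma_i\sigma_j+\sum_ih_i\sigma_i)\), where \(J_{ij}\ge0\).
The algorithm of Jerrum and Sinclair \cite{JS} requires all \(h_i\) to have the same sign. Here the signs are arbitrary.

\begin{corollary}
Fix \(\delta>0\), and fix bounds on the maximum degree, the couplings and the \(|h_i|\).
Suppose that the partition function does not vanish at any complex field \(h'\) with \(\max_i|h_i'-h_i|\le\delta\).
Then the model can be sampled within total variation distance \(\varepsilon\) in time polynomial in \(n/\varepsilon\).
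\end{corollary}
\begin{proof}
Put \(\sigma_i=2x_i-1\). The log-weight has increments \(2h_i+2\sum_jJ_{ij}\sigma_j\), which are bounded, local and nondecreasing.
Up to a nonzero factor, \(Z(y)\) is the partition function at field \(h+y/2\). Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Counting Within a Phase}

\begin{corollary}
Fix \(\Delta,B,\delta\). Let \(g_0\) and \(g_1\) be \((\Delta,B)\)-ferromagnets on the same graph, and suppose that \(g_t=(1-t)g_0+tg_1\) has gap \(\delta\) for all \(t\in[0,1]\).
Then there is an FPRAS for \(\sum_xe^{g_1(x)}\big/\sum_xe^{g_0(x)}\).
\end{corollary}
\begin{proof}
Each \(g_t\) is a \((\Delta,B)\)-ferromagnet.
Let \(M=\lceil2Bn\rceil\), so that \(|g_1-g_0|\le M\).
The ratio is the product, over \(0\le k<M\), of the expectations of \(e^{(g_1-g_0)/M}\) under the Gibbs measure of \(g_{k/M}\).
This random variable lies in \([1/e,e]\).
By Theorem~\ref{thm:main} and Hoeffding's inequality, each expectation can be estimated in polynomial time to relative error \(\varepsilon/(2M)\), with failure probability at most \(1/(4M)\).
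Multiplying the estimates gives relative error at most \(\varepsilon\) with probability at least \(3/4\).
\end{proof}

Neither endpoint has to be an easy instance.

\section{Conclusion}

For bounded-degree ferromagnets with bounded interactions, metastability alone does not make sampling hard.
A local recursion finds the right phase on every instance, up to a constant shift of the field, and a gap at that instance lets the Glauber dynamics remove the shift.
Any family without a polynomial-time sampler must therefore have zeros arbitrarily close to its own parameters.

Two questions remain.
The first is whether a gap at one point also gives an FPRAS for the partition function itself. One route would be to extend Theorem~\ref{thm:tail} to pinnings drawn from \(\mu\), and to use it to estimate the entropy.
The second is what happens as the gap closes. An FPRAS for all of \BIS\ would have to handle gaps that are polynomially small in \(n\), and in that range the running-time bounds for both of our stages are superpolynomial.

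\end{document}
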